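\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\crn}[1]{\lVert#1\rVert_{\mathrm{cr}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Growth rates for conformally natural extension]{Optimal growth rates for conformally natural extension of circle maps}
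\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the distortion of a conformally natural extension must grow. A circle map with some $K$-quasiconformal extension has a natural extension that is $O(K)$-bilipschitz in the hyperbolic metric, hence $O(K^2)$-quasiconformal, and neither exponent can be lowered. We also prove that the distortion of quadrilaterals determines the extremal dilatation up to a logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disk with its hyperbolic metric $d$, and let $\Aut\D$ be its group of conformal automorphisms. For a sense-preserving homeomorphism $h$ of $\T=\partial\D$, let $K(h)$ be the least maximal dilatation of a quasiconformal extension of $h$ to $\D$. The map $h$ is quasisymmetric if $K(h)<\infty$. An extension operator $h\mapsto F_h$ is \emph{conformally natural} if
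\begin{equation}\label{natural}
F_{g_1\circ h\circ g_2}=g_1\circ F_h\circ g_2\qquad\text{for all}\quad g_1,g_2\in\Aut\D .
\end{equation}
If $\Gamma$ is a Fuchsian group and $h\Gamma h^{-1}\subset\Aut\D$, we call $h$ compatible with $\Gamma$. In this case $K_\Gamma(h)$ denotes the least dilatation of a $\Gamma$-equivariant extension. A natural extension is equivariant for every such $\Gamma$. Douady and Earle~\cite{DE} established the following result; see also~\cite{Tu} and the survey~\cite{Ma}.

\begin{theorem}\label{known}
There is a conformally natural operator that extends each quasisymmetric map $h$ to an $L$-bilipschitz homeomorphism of $(\D,d)$, with $L$ depending only on $K(h)$.
\end{theorem}

The dilatation bounds known for the Douady--Earle extension~\cite{DE,HM} and for the minimal Lagrangian extension~\cite{Se} are exponential in $K(h)$. Polynomial bounds come from deformation arguments. The method of Reimann and Thurston turns a $K$-quasiconformal conjugacy into a $K^{3/2}$-bilipschitz one~\cite{Re}, \cite[Appendix B]{McB}. The classical comparison of the Teichm\"uller metrics $\frac12\log K_\Gamma$ and $\frac12\log K$ carries the factor $3$~\cite[V.4.7]{Le}. In both cases the evident lower bound for the exponent is $1$, and to our knowledge the true exponents have not been found. We show that they are $1$ and $2$, respectively.

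Two smaller measures of distortion enter the statements. For disjoint closed arcs $U,V\subset\T$, let $\Mod(U,V)$ be the modulus of the family of curves joining them in $\D$. Put
\[
M(h)=\sup_{U,V}\frac{\Mod(hU,hV)}{\Mod(U,V)},\qquad
\crn{h}=\sup_{\operatorname{cr}(Q)=1}\abs{\log\operatorname{cr}(hQ)},
\]
where $Q=(a,b,c,e)$ is a cyclically ordered quadruple in $\T$ and $\operatorname{cr}(Q)=\frac{(b-a)(e-c)}{(c-b)(e-a)}$. It is classical~\cite{BA,Le} that
\begin{equation}\label{chain}
\max\big(\crn{h},\crn{h^{-1}}\big)\le \pi M(h),\qquad 1\le M(h)=M(h^{-1})\le K(h).
\end{equation}
Below, $C$ is an absolute constant and $\Lip$ refers to the metric $d$.

\begin{theorem}\label{main}
There is a conformally natural operator that extends each quasisymmetric map $h$ to a homeomorphism $F$ of $\D$ with
\[
\Lip(F)\le C(1+\crn{h})\qquad\text{and}\qquad \Lip(F^{-1})\le C(1+\crn{h^{-1}}).
\]
\end{theorem}

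\begin{corollary}\label{surfaces}
Every $K$-quasiconformal homeomorphism between hyperbolic Riemann surfaces is homotopic to a $CK$-bilipschitz homeomorphism.
\end{corollary}

The constant does not depend on the topology or the injectivity radius, and the surfaces may be of infinite type. The linear rate cannot be improved (Example~\ref{power}). For the dilatation, the optimal rate turns out to be quadratic.

\begin{theorem}\label{equiv}
If $h$ is quasisymmetric and compatible with $\Gamma$, then
\begin{equation}\label{quad}
K_\Gamma(h)\le C\,M(h)^2\le C\,K(h)^2 .
\end{equation}
In every genus $\ge2$ there are a closed surface group $\Gamma$, a constant $c>0$ and compatible maps $h_n$ such that $K(h_n)\to\infty$ and
\begin{equation}\label{lower}
K_\Gamma(h_n)\ge c\,M(h_n)^2,\qquad K_\Gamma(h_n)\ge \frac{c\,K(h_n)^2}{\log^4(2K(h_n))}.
\end{equation}
\end{theorem}

Thus no conformally natural extension has dilatation $O(K(h)^{2-\epsilon})$. If $\tau_\Gamma$ and $\tau$ are the metrics of the Teichm\"uller space of $\Gamma$ and of the universal Teichm\"uller space, then $\tau\le\tau_\Gamma\le2\tau+C$, and the factor $2$ is best possible. McMullen~\cite{McA} showed that nonamenability makes the inclusion of the first space into the second a contraction. Theorem~\ref{equiv} gives the largest possible size of this effect at long distances.

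The second inequality in~\eqref{lower} depends on a result about arbitrary circle maps. Anderson and Hinkkanen~\cite{AH} disproved the conjecture that $K(h)=M(h)$. The Beurling--Ahlfors extension~\cite{BA} bounds $K(h)$ by an exponential function of $M(h)$, and we know of no better general estimate. In fact the two quantities are nearly proportional.

\begin{theorem}\label{quadr}
For every quasisymmetric map, $K(h)\le C\,M(h)\log^2(2M(h))$.
\end{theorem}

One step in the proof of Theorem~\ref{main}, Lemma~\ref{straight}, uses a construction by which Kovalev~\cite{Ko} obtained linear bounds for Euclidean bilipschitz extension from a line. One composes a Riemann map with an extension of its boundary correspondence and estimates the Riemann map with absolute constants. Here this composition straightens two grafted planes, and the distortion of the given map enters at a single step, an earthquake spread over the grafted strips. Combining shearing with grafting is the idea behind the complex earthquakes of McMullen~\cite{McC} and of Epstein, Marden and Markovic~\cite{EMM}. Lemma~\ref{straight} is a form of the Sullivan--Epstein--Marden theorem~\cite{EM}.

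Our estimates say nothing new when $K(h)$ is close to $1$. We do not know whether the logarithms in~\eqref{lower} and Theorem~\ref{quadr} are needed, or whether the exponent $3/2$ can be lowered for hyperbolic $3$-manifolds.

The results we quote are stated in \S\ref{prelim}. Grafted planes are straightened in \S\ref{conf}, and \S\ref{mainproof} proves Theorem~\ref{main}, Corollary~\ref{surfaces} and~\eqref{quad}. Theorem~\ref{quadr} is proved in \S\ref{quadproof}, independently of these. The examples in \S\ref{examples} supply the lower bounds.

\section{Preliminaries}\label{prelim}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. Hyperbolic metrics have curvature $-1$, and $dA$ is hyperbolic area.

An arc of $\T$ spans the geodesic with the same endpoints. For disjoint closed arcs $U,V$, let $\sigma(U,V)$ be the common perpendicular segment of the geodesics they span, and let $\delta=\delta(U,V)$ be its length. Define $\sigma^*$ and $\delta^*$ in the same way from the two complementary arcs. The segments $\sigma$ and $\sigma^*$ bisect each other, and $\sinh\frac\delta2\sinh\frac{\delta^*}2=1$. Together with the standard asymptotics of the modulus of a quadrilateral, this gives
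\begin{equation}\label{modulus}
\min(\delta,\delta^*)\le2,\qquad \max(\delta,\delta^*)\ge1,\qquad \Mod(U,V)\asymp\frac{1+\delta^*}{1+\delta}.
\end{equation}

A \emph{measured lamination} is a locally finite measure $\mu$ on the space of geodesics of $\D$ whose support consists of pairwise disjoint geodesics, called leaves. Its strata are the leaves and the components of the complement of their union. Its norm $\norm\mu$ is the supremum of the mass of the leaves that meet a geodesic segment of length $1$.

The \emph{grafted plane} $G=G(\mu)$ is obtained from $\D$ by replacing each leaf $\ell$ of positive mass with the strip $\ell\times[0,\mu\{\ell\}]$. The two edges of the strip correspond to the two sides of $\ell$. Let $\pi\colon G\to\D$ collapse the strips. For $p,p'\in G$, let $\mu_{pp'}$ be the restriction of $\mu$ to the leaves between $p$ and $p'$. Here a strip that contains $p$ or $p'$ contributes only the part of its width that lies between these points. Let $m(p,p')$ be the mass of $\mu_{pp'}$. For $s>0$, the formula
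\[
d_s(p,p')=d(\pi p,\pi p')+s\,m(p,p')
\]
defines a metric on $G$. This metric is geodesic, because both terms are additive along the lift of the segment $[\pi p,\pi p']$.

For a leaf $\ell$ between $p$ and $p'$, let $X_\ell$ be the M\"obius vector field that translates along $\ell$ with unit speed, to the left as seen from $p$. Divide these leaves into consecutive groups, ordered from $p$ to $p'$, with $\mu_{pp'}$-masses $m_1,\dots,m_k$, and choose a leaf $\ell_j$ in each group. For $t\in\C$, the products
\begin{equation}\label{product}
\exp(tm_1X_{\ell_1})\circ\dots\circ\exp(tm_kX_{\ell_k})
\end{equation}
converge, as the division is refined, to a M\"obius transformation $Z_t(p,p')$. These transformations satisfy $Z_t(p,p'')=Z_t(p,p')Z_t(p',p'')$; see~\cite{EM}. Fix a base point $p_0\in G$.

The first proposition combines Thurston's earthquake theorem~\cite{Th} with the norm estimate of Gardiner, Hu and Lakic~\cite{GHL}, see also~\cite{Hu}. We state it on the grafted plane, where the usual ambiguity on leaves of positive mass disappears.

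\begin{proposition}\label{quake}
A quasisymmetric map $h$ determines a unique measured lamination $\mu$ and a bijection $E\colon G(\mu)\to G(\mu')$, where $\mu'=h_*\mu$, with the following properties.

(a) For some $g\in\Aut\D$ we have $\pi E(p)=gZ_1(p_0,p)(\pi p)$. The map $E$ preserves $m$ and the width coordinate of each strip. Its inverse is given by a formula of the same kind, with $\mu'$ and $Z_{-1}$.

(b) If $\pi p\to\xi\in\T$, then $\pi E(p)\to h(\xi)$.

Moreover, $\norm\mu\lesssim\crn{h}$ and $\norm{\mu'}\lesssim\crn{h^{-1}}$.
\end{proposition}

Imaginary values of $t$ correspond to bending. By~\cite[\S4]{EMM}, a plane in hyperbolic space that is bent along a lamination of small norm is embedded and is the dome of a Jordan domain. The description of this domain by support planes and the nearest point retraction~\cite{EM,KP} reads as follows.

\begin{proposition}\label{bend}
There is an absolute constant $c_0>0$ with the following property. Let $s>0$ and $s\norm\mu\le c_0$, and put $B_p=Z_{-is}(p_0,p)$. Then $b(p)=B_p(\pi p)$ is a homeomorphism of $(G,d_s)$ onto a Jordan domain $\Omega\subset\widehat\C$. For every $p$, the disk $B_p(\D)$ lies in $\Omega$, and $B_p$ maps the ideal boundary of the stratum containing $\pi p$ into $\partial\Omega$.
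\end{proposition}

Theorem~\ref{known} will be applied only to maps of absolutely bounded distortion. We combine it with the standard boundary theory of quasi-isometries.

\begin{proposition}\label{bary}
Let $\kappa$ be a quasi-isometry of $(\D,d)$, and let $\Psi$ be the Douady--Earle extension of its boundary map. Then $\Psi$ is a bilipschitz homeomorphism at bounded distance from $\kappa$, with bounds that depend only on the quasi-isometry constants of $\kappa$.
\end{proposition}

\section{Straightening a grafted plane}\label{conf}

\begin{lemma}\label{straight}
If $s>0$ and $s\norm\mu\le c_0$, there is a homeomorphism $S\colon G(\mu)\to\D$ such that
\begin{equation}\label{Sbounds}
d(Sp,Sp')\asymp d_s(p,p')\qquad\text{and}\qquad d(Sp,\pi p)\lesssim1 .
\end{equation}
The map $S$ is determined by $\mu$ and $s$, and its construction commutes with $\Aut\D$.
\end{lemma}

\begin{proof}
Take $b$ and $\Omega$ from Proposition~\ref{bend}. Let $d_\Omega$ be the hyperbolic metric of $\Omega$ and $\rho_\Omega$ its density. We first show that
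\begin{equation}\label{bbl}
d_\Omega(b(p),b(p'))\asymp d_s(p,p').
\end{equation}
Both spaces are geodesic and $b$ is a homeomorphism. It is therefore enough to prove~\eqref{bbl}, with absolute constants, for fixed $p$ and all $p'$ sufficiently close to $p$. A change of base point composes $b$ with a M\"obius transformation. So we may assume that $p_0=p$ and $\pi p=0$.

Now $\D\subset\Omega$, which gives $\rho_\Omega(0)\le2$. The origin lies in the convex hull of the ideal boundary of its stratum. Hence $\T\cap\partial\Omega$ contains points $a,a'$ with $\abs{a-a'}\ge1$. The map $z\mapsto z/(1-z/a')$ fixes $0$ with derivative $1$, sends $a'$ to $\infty$, and sends $a$ into $\overline\D$. Koebe's theorem, applied to the image of $\Omega$, yields
\begin{equation}\label{koebe}
1/2\le\rho_\Omega(0)\le2 .
\end{equation}

Write $x=\pi p'$, $m=m(p,p')$ and $\epsilon=d_s(p,p')$, so that $\epsilon\asymp\abs x+sm$. The leaves between $p$ and $p'$ pass within $O(\epsilon)$ of the origin, and the half-planes they bound on the side of $p'$ are nested. Their normals toward $p'$ therefore agree near the origin up to $O(\epsilon)$. Thus there is a Euclidean unit vector $n$ such that
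\[
-iX_\ell(0)=n/2+O(\epsilon)\quad\text{for all these leaves},\qquad \re(x\bar n)\ge-C\epsilon^2 .
\]
The last inequality holds because the segment from $0$ to $x$ either crosses such a leaf toward $p'$ or runs along it. (If there are no such leaves, take $n=x/\abs x$.) Expanding~\eqref{product} with $t=-is$, we obtain
\[
b(p')=x-is\int X_\ell(0)\,d\mu_{pp'}(\ell)+O(\epsilon^2)=x+\frac{sm}2\,n+O(\epsilon^2).
\]
The two leading terms cannot cancel, so $\abs{b(p')}\asymp\epsilon$ for small $\epsilon$. In view of~\eqref{koebe}, this proves~\eqref{bbl}.

Let $\Phi\colon\D\to\Omega$ be a Riemann map, and put $\kappa=\pi\circ b^{-1}\circ\Phi$. By the definition of $\norm\mu$,
\[
d(\pi p,\pi p')\le d_s(p,p')\le(1+c_0)\,d(\pi p,\pi p')+c_0 .
\]
Since $\Phi$ is an isometry, \eqref{bbl} shows that $\kappa$ is a surjective quasi-isometry with absolute constants. Let $\Psi$ be the map given by Proposition~\ref{bary}, and define
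\[
S^{-1}=b^{-1}\circ\Phi\circ\Psi^{-1}.
\]
The first estimate in~\eqref{Sbounds} follows from~\eqref{bbl}. For the second, note that $Sp=\Psi(\zeta)$ and $\pi p=\kappa(\zeta)$, where $\zeta=\Phi^{-1}(b(p))$.

Another choice of $p_0$ or $\Phi$ precomposes $\Phi^{-1}\circ b$'s inverse, and hence $\kappa$, with an element of $\Aut\D$. By the naturality of the Douady--Earle extension, $\Psi$ is precomposed with the same element, so $S$ does not change. Moving $\mu$ by $g\in\Aut\D$ replaces $\kappa$ and $\Psi$ with $g\circ\kappa$ and $g\circ\Psi$. This gives the last assertion.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{mainproof}

Let $\mu$, $\mu'$ and $E$ be as in Proposition~\ref{quake}. Set
\[
s=\frac{c_0}{c_0+\norm\mu},\qquad s'=\frac{c_0}{c_0+\norm{\mu'}} .
\]
Lemma~\ref{straight} applies to $(\mu,s)$ and to $(\mu',s')$, and yields maps $S$ and $S'$. Our extension is
\begin{equation}\label{defF}
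F=S'\circ E\circ S^{-1}.
\end{equation}
The outer factors are bilipschitz with absolute constants, so only $E$ has to be estimated.

We claim that
\begin{equation}\label{slide}
d(\pi Ep,\pi Ep')\le d(\pi p,\pi p')+m(p,p').
\end{equation}
Write $x=\pi p$ and $x'=\pi p'$. By Proposition~\ref{quake}(a), the left side equals $d(x,Z_1(p,p')x')$. Consider a product $T_1\cdots T_k$ as in~\eqref{product}, with $t=1$. Choose points $x_j\in\ell_j$, in order, on the segment $[x,x']$. The isometry $T_1$ moves $x_1$ by the distance $m_1$, whence
\[
d(x,T_1\cdots T_kx')\le d(x,x_1)+m_1+d(x_1,T_2\cdots T_kx').
\]
By induction, the left side is at most $d(x,x')+\sum m_j$. Passing to the limit gives~\eqref{slide}.

Since $E$ preserves $m$ and $s,s'\le1$, it follows that
\[
d_{s'}(Ep,Ep')\le d(\pi p,\pi p')+2m(p,p')\le\frac2s\,d_s(p,p').
\]
The same argument with $Z_{-1}$ shows that $E^{-1}$ is $(2/s')$-Lipschitz. Hence $F$ is a homeomorphism of $\D$, and the norm bounds of Proposition~\ref{quake} give
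\[
\Lip(F)\lesssim1+\norm\mu\lesssim1+\crn h,\qquad
\Lip(F^{-1})\lesssim1+\norm{\mu'}\lesssim1+\crn{h^{-1}} .
\]
The maps $S$ and $S'$ stay at bounded distance from the collapsing maps. By Proposition~\ref{quake}(b), $F$ therefore has boundary values $h$.

Finally, replace $h$ with $g_1\circ h\circ g_2$. By the uniqueness in Proposition~\ref{quake}, the laminations $\mu$ and $\mu'$ are moved by $g_2^{-1}$ and $g_1$, and $E$ is transformed accordingly. The numbers $s$ and $s'$ do not change. Now~\eqref{natural} follows from the last assertion of Lemma~\ref{straight}. \qed

\begin{proof}[Proof of Corollary~\ref{surfaces} and of~\eqref{quad}]
By~\eqref{chain}, the map $F$ is $CM(h)$-bilipschitz, so its dilatation is at most $C^2M(h)^2$. If $h$ is compatible with $\Gamma$, then $F$ is equivariant by~\eqref{natural}. This proves~\eqref{quad}. For the corollary, let $h$ be the boundary map of a lift of the given homeomorphism, so that $M(h)\le K$. The map $F$ and the geodesic homotopy between $F$ and the lift are equivariant, and they descend to the surfaces.
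\end{proof}

\begin{remark}
The estimate is easy to see on a single strip. A leaf of mass $m$ is thickened to width $sm$ in the source and to width $s'm$ in the target. In Euclidean coordinates on these strips, the derivative of $E$ and its inverse are
\[
\begin{pmatrix}1&\pm1/s\\0&s'/s\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&\mp1/s'\\0&s/s'\end{pmatrix}.
\]
Using separate scales $s$ and $s'$ is what separates the two bounds in Theorem~\ref{main}.
\end{remark}

\section{Proof of Theorem~\ref{quadr}}\label{quadproof}

For a finite measure $\nu$ on the space of geodesics, whose members may now cross, define
\[
a_\nu(z)=\nu\{\gamma: d(z,\gamma)\le1\},\qquad \En(\nu)=\int_\D a_\nu^2\,dA .
\]
If $d(z,\gamma)\le1$, the endpoints of $\gamma$ subtend at $z$ an angle of at least $2\arccos(\tanh1)>\pi/3$.

The first lemma adapts the description of extremal dilatation by polygons and extremal lengths, due to Strebel~\cite{St2} and Kerckhoff~\cite{Ke}.

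\begin{lemma}\label{dual}
Suppose that $\Lambda\ge1$ and $\En(h_*\nu)\le\Lambda\En(\nu)$ for every finite measure $\nu$. Then $K(h)\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Let $P\subset\T$ be a finite set with at least four points. Let $f$ be the extremal quasiconformal self-map of $\D$ that agrees with $h$ on $P$, and let $K_P$ be its dilatation. By a normal family argument, it suffices to prove that $K_P\lesssim\Lambda$. We may assume that $K_P>1$.

By Teichm\"uller's theorem for polygons~\cite{St2}, there are rational quadratic differentials $q$ and $q'$ in whose natural coordinates $f(x+iy)=K_Px+iy$. They are real along $\T$, and their only poles are simple ones in $P$ and $h(P)$, respectively. Normalize them so that $\int_\D\abs q=1$ and $\int_\D\abs{q'}=K_P$. Let $\rho$ and $\rho'$ be the ratios of $\abs q^{1/2}$ and $\abs{q'}^{1/2}$ to the hyperbolic length element.

All but finitely many horizontal trajectories $\alpha$ of $q$ in $\D$ are crosscuts with endpoints in $\T\setminus P$, and these crosscuts sweep out finitely many rectangles. Let $\gamma_\alpha$ be the hyperbolic geodesic with the same endpoints as $\alpha$. Let $\nu$ be the image of the transverse measure $dy$ under $\alpha\mapsto\gamma_\alpha$.

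The curve $f(\alpha)$ and its reflection in $\T$ form a closed trajectory of $q'$. Such a trajectory minimizes $q'$-length in its free homotopy class in $\widehat\C\setminus h(P)$~\cite[\S17]{St}. The maps $f$ and $h$ send each component of $\T\setminus P$ onto the same arc. Hence every curve in $\D$ with the same endpoints as $h(\gamma_\alpha)$ has $q'$-length at least $K_P\abs\alpha_q$, where $\abs\alpha_q$ is the $q$-length of $\alpha$. Apply this to the curves at signed distance $r\in[-1,1]$ from the geodesic $h(\gamma_\alpha)$, and integrate in $r$:
\[
2K_P\abs\alpha_q\le\int_{\{z:\ d(z,h(\gamma_\alpha))\le1\}}\rho'\,dA .
\]
Since $\int\abs\alpha_q\,dy=1$, a further integration gives
\[
2K_P\le\int_\D\rho'\,a_{h_*\nu}\,dA\le K_P^{1/2}\En(h_*\nu)^{1/2}.
\]
Thus $K_P\le\Lambda\En(\nu)$, and it remains to show that $\En(\nu)\lesssim1$.

If $d(z,\gamma_\alpha)\le1$, then $\alpha$ meets the geodesics through $z$ for a set of directions of measure at least $\pi/3$. The transverse measure of the trajectories that meet a given geodesic is at most the $q$-length of that geodesic. Integrating over directions, we get
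\[
a_\nu(z)\lesssim\int_\D\frac{\rho(w)}{\sinh d(z,w)}\,dA(w).
\]
This integral operator is bounded on $L^2(dA)$ by Schur's test. Indeed, let $u$ be the square root of a Poisson kernel. The mean of $u$ over the circle of radius $r$ about $z$ is at most $C(1+r)e^{-r/2}u(z)$, so the operator maps $u$ to a function bounded by $Cu$. Consequently $\En(\nu)\lesssim\int\rho^2\,dA=1$.
\end{proof}

\begin{lemma}\label{see}
Let $U,V\subset\T$ be disjoint closed arcs. The set of points at which both arcs have harmonic measure at least $1/12$ has area at most $C\Mod(U,V)$.
\end{lemma}

\begin{proof}
Pass to the upper half-plane with $U=[-R,-1]$ and $V=[1,R]$, so that $\delta^*=\log R$. A point $x+iy$ of the set lies within Euclidean distance $Cy$ of both arcs, and $y\le C(R-1)$. Hence
\[
1+\abs x\le Cy\le C^2(R-1).
\]
This region has hyperbolic area $\lesssim1+\log R$, and it is empty unless $\log R\gtrsim1$. In the latter case $\Mod(U,V)\asymp1+\log R$ by~\eqref{modulus}.
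\end{proof}

We turn to the theorem. Write $M=M(h)$, and fix a finite measure $\nu$. For $w\in\D$, divide $\T$ into twelve closed arcs of harmonic measure $1/12$ at $w$, depending continuously on $w$. A geodesic that passes within distance $1$ of $w$ separates two of these arcs. There are boundedly many pairs of disjoint arcs in the partition, so it is enough to treat one such pair $J_w,J_w'$. Let
\[
\sigma_w=\sigma(h^{-1}J_w,h^{-1}J_w'),\qquad N_w=\{z:d(z,\sigma_w)\le1\}.
\]
Since $\Mod(J_w,J'_w)\asymp1$, the length of $\sigma_w$ is $\lesssim M$ by~\eqref{modulus}.

If $h(\gamma)$ separates $J_w$ from $J'_w$, then $\gamma$ meets $\sigma_w$. The unit disk about the point of intersection lies in $N_w$ and within distance $1$ of $\gamma$. So the contribution of our pair to $a_{h_*\nu}(w)$ is at most $C\int_{N_w}a_\nu\,dA$. By Lemma~\ref{dual}, the theorem reduces to the inequality
\begin{equation}\label{goal}
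\int_\D\Big(\int_{N_w}a_\nu\,dA\Big)^2dA(w)\lesssim M\log^2(2M)\,\En(\nu).
\end{equation}

As in the proof of Haagerup's inequality~\cite{Ha}, we organize the segments by their position relative to a root. Let $o_w$ be the point of $\sigma_w$ nearest to the origin. The Cauchy--Schwarz inequality with the weight $1+d(z,o_w)$ gives
\begin{equation}\label{CS}
\Big(\int_{N_w}a_\nu\,dA\Big)^2\lesssim\log(2M)\int_{N_w}a_\nu(z)^2\big(1+d(z,o_w)\big)\,dA(z).
\end{equation}
For $z\in\D$ and an integer $k\ge0$, let
\[
W_k(z)=\{w:\ z\in N_w,\ d(z,o_w)\ge k\}.
\]
This set is empty when $k>CM$. We will prove that
\begin{equation}\label{Wk}
\area W_k(z)\lesssim\frac M{1+k}.
\end{equation}
Summing~\eqref{Wk} over $k$ shows that the integral of $1+d(z,o_w)$ over $w\in W_0(z)$ is $\lesssim M\log(2M)$. Then~\eqref{goal} follows from~\eqref{CS} and Fubini's theorem.

Consider first $k=0$, and let $w\in W_0(z)$. Let $U,V$ be the arcs $h^{-1}J_w,h^{-1}J'_w$ if $\sigma_w$ has length at least $1$, and their closed complementary arcs otherwise. In both cases $\delta(U,V)\ge1$, the point $z$ is within distance $2$ of $\sigma(U,V)$, and $hU,hV$ have harmonic measure at least $1/12$ at $w$. The first two facts imply that both gaps between $U$ and $V$ have harmonic measure $\gtrsim1$ at $z$.

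Divide $\T$ into a large absolute number of arcs of equal harmonic measure at $z$, so that each gap contains one of them. Removing the interiors of these two small arcs leaves closed arcs $U_1\supset U$ and $V_1\supset V$. The pair $(U_1,V_1)$ belongs to a list of bounded length that depends only on $z$, and $\Mod(U_1,V_1)\lesssim1$. Thus $\Mod(hU_1,hV_1)\lesssim M$, and Lemma~\ref{see} gives $\area W_0(z)\lesssim M$. This proves~\eqref{Wk} for all $k$ up to any absolute constant.

Now let $k$ be large and $w\in W_k(z)$. Choose $z'\in\sigma_w$ with $d(z,z')\le1$. Unless $o_w=0$, the triangle with vertices $0,o_w,z'$ has angle at least $\pi/2$ at $o_w$. Therefore $o_w$ lies within distance $1$ of $[0,z']$, and within distance $2$ of $[0,z]$. Let $z_k$ be the point of $[0,z]$ at distance $k-2$ from $z$; it does not depend on $w$. By the convexity of the distance to $\sigma_w$, both $z$ and $z_k$ lie within distance $2$ of $\sigma_w$.

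The segment $\sigma_w$ has length at least $k-1\ge2$. It therefore lies within an absolute distance of every geodesic joining $h^{-1}J_w$ to $h^{-1}J'_w$, as one sees by normalizing these arcs to $\{\abs x\le1\}$ and $\{\abs x\ge R\}$ in the half-plane. So every such geodesic passes within an absolute distance $C_1$ of both $z$ and $z_k$.

Draw the perpendiculars to $[z,z_k]$ at the two points at distance $C_1+1$ from its ends. They cut off disjoint closed arcs $U_k,V_k$ with $\delta(U_k,V_k)\ge k/2$, provided that $k$ exceeds an absolute constant. Each of the geodesics above crosses both perpendiculars, so it has one endpoint in $U_k$ and one in $V_k$. By connectedness, one of the arcs $J_w,J_w'$ lies in $hU_k$ and the other lies in $hV_k$. Lemma~\ref{see} and~\eqref{modulus} now give
\[
\area W_k(z)\lesssim\Mod(hU_k,hV_k)\le M\Mod(U_k,V_k)\lesssim M/k .
\]
This proves~\eqref{Wk}, and with it the theorem. \qed

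\section{Examples}\label{examples}

The linear rate in Theorem~\ref{main} and Corollary~\ref{surfaces} is necessary even if naturality is dropped.

\begin{example}\label{power}
For $K\ge1$, the map $f(z)=z\abs z^{K-1}$ of the upper half-plane is $K$-quasiconformal and descends to a map between annuli. Every bilipschitz homeomorphism $F$ with the same boundary values has $\Lip(F)\ge K$.
\end{example}

\begin{proof}
The maps $F$ and $f$ are quasi-isometries with the same boundary values, so they are at bounded distance from each other. Hence $d(F(i),F(it))\ge K\log t-O(1)$ as $t\to\infty$, while $d(i,it)=\log t$.
\end{proof}

The next example completes the proof of Theorem~\ref{equiv}. Take a pseudo-Anosov mapping class of a closed surface of genus at least $2$, with stretch factor $\lambda>1$. It is represented by a self-map $\varphi$ of a Riemann surface $\D/\Gamma$ that has the form $x+iy\mapsto\lambda x+iy/\lambda$ in the natural coordinates of a holomorphic quadratic differential $q$; see~\cite{FM}.

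\begin{example}\label{pA}
Let $h$ be the boundary map of a lift $f$ of $\varphi$. Then for $n\ge1$,
\[
K_\Gamma(h^n)=\lambda^{2n},\qquad M(h^n)\asymp\lambda^n,\qquad \lambda^n\lesssim K(h^n)\lesssim n^2\lambda^n,
\]
with constants depending on $\varphi$. In particular, the maps $h_n=h^n$ satisfy~\eqref{lower}.
\end{example}

\begin{proof}
Constants in this proof may depend on $\varphi$. The first equality is Teichm\"uller's extremality theorem. The lower bounds for $M(h^n)$ and $K(h^n)$ then follow from~\eqref{quad}. By Theorem~\ref{quadr}, it remains to prove that $M(h^n)\lesssim\lambda^n$.

The singular flat metric of $q$ lifts to a $\mathrm{CAT}(0)$ metric on $\D$ that is quasi-isometric to $d$. Any two points of $\T$ are joined by a flat geodesic, which lies within a uniform Hausdorff distance of the hyperbolic one. Hence $1+\delta(U,V)$ is comparable to $1$ plus the flat distance between flat geodesics spanned by $U$ and $V$.

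For $j\in\mathbb Z$, the map $f^j$ is $\lambda^{\abs j}$-bilipschitz in the flat metric. It also takes flat geodesics to flat geodesics, since an affine map preserves the condition that the angles at a cone point be at least $\pi$.

Fix $U,V$, and put $u_j=1+\delta(h^jU,h^jV)$ and $v_j=1+\delta^*(h^jU,h^jV)$. We have shown that
\begin{equation}\label{flare}
u_i\lesssim\lambda^{\abs{i-j}}u_j,\qquad v_i\lesssim\lambda^{\abs{i-j}}v_j .
\end{equation}
By~\eqref{modulus}, $\min(u_j,v_j)\le3$ for every $j$, and
\[
\frac{\Mod(h^nU,h^nV)}{\Mod(U,V)}\asymp\frac{v_n}{v_0}\cdot\frac{u_0}{u_n}.
\]
If $u_j\le3$ for all $0\le j\le n$, or if $v_j\le3$ for all these $j$, then the right side is $\lesssim\lambda^n$ by~\eqref{flare}. Otherwise there are indices $i,j\in\{0,\dots,n\}$ with $\abs{i-j}\le1$, $u_i\le3$ and $v_j\le3$. In that case the right side is at most $v_nu_0\lesssim\lambda^{n-j}\lambda^i\lesssim\lambda^n$.
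\end{proof}

Example~\ref{pA} applies to every pseudo-Anosov map of a closed surface. It shows that the stable translation length of a lift, acting on the universal Teichm\"uller space, is $\frac12\log\lambda$. This is exactly half of the translation length on the Teichm\"uller space of the surface.

\end{document}
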